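\documentclass{elsart}
\usepackage{amsmath,amssymb}
\begin{document}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\hX}{\hat{X}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\Oi}{O(s^{-\infty})}
\newcommand{\supp}{\operatorname{supp}}

\begin{frontmatter}
\title{Cusp geometry and the finiteness of the $L^2$ index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
On a compact manifold with corners of arbitrary codimension, completed by cylindrical ends, every Dirac operator of product type is shown to have finite-dimensional $L^2$ kernel. No invertibility is assumed at the faces. More generally, the operator is Fredholm for all polynomial weights outside a discrete set. The proof places its low-energy behavior in a Hardy field. As a consequence, the cobordism invariance of the index is extended beyond the fully elliptic case.
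\end{abstract}
\end{frontmatter}

\section{Introduction}

Atiyah, Patodi and Singer \cite{aps} recognized in the index problem on a manifold with boundary a question about square integrable solutions on a manifold with a cylindrical end. The Dirac operator is Fredholm there only if the boundary operator is invertible. Still, separation of variables shows that the $L^2$ kernel is finite-dimensional, so there is always an index to compute. M\"uller \cite{muller} took up the same problem for corners of codimension two, and computed the $L^2$ index when the operator on the corner is invertible. Without such a hypothesis, the first question is whether the index exists at all. We answer it here in every codimension.

Let $X$ be a compact manifold with corners, with embedded, possibly disconnected hyperfaces $H_1,\ldots,H_k$. Set $F_I=\bigcap_{j\in I}H_j$ and $F_\emptyset=X$. Attaching half-cylinders gives the complete manifold
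\[\hX=\bigcup_I F_I\times[0,\infty)^I.\]
The cylinder coordinates, extended by $0$, are Lipschitz functions $t_j$, and $\{t_j>0\}=\hat H_j\times(0,\infty)$. Fix a metric and a Hermitian bundle of product form on slight enlargements of these cylinders. A formally self-adjoint elliptic differential operator $D$ of order $1$ is \emph{of Dirac type at infinity} if on each of them
\begin{equation}\label{dt}
D=c_j\partial_{t_j}+D_j,\qquad c_j^*=-c_j,\quad c_j^2=-1,\quad c_jD_j+D_jc_j=0,
\end{equation}
with $c_j$ and $D_j$ independent of $t_j$. Every twisted Dirac operator built from product data qualifies. In the variables $x_j=1/t_j$ it is a cusp operator, and (\ref{dt}) is the translation-invariant form of the Dirac type condition of Moroianu \cite{mor}. Set $r=|t|$, $\rho=(1+r^2)^{1/2}$, and
\[L^2_\beta=\rho^\beta L^2,\qquad W_\beta=\{u\in L^2_\beta;\ Du\in L^2_{\beta-1}\},\qquad \ker_\beta D=\ker D\cap L^2_\beta.\]

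\begin{thm}\label{main}
Let $D$ be of Dirac type at infinity on $\hX$. Then
\begin{enumerate}
\item $\ker_\beta D$ is finite-dimensional for every $\beta\in\R$; in particular, the $L^2$ kernel of $D$ is finite-dimensional;
\item there is a closed discrete set $\Sigma\subset\R$ such that $D:W_\beta\to L^2_{\beta-1}$ is Fredholm for $\beta\notin\Sigma$.
\end{enumerate}
\end{thm}

Index theory on manifolds with corners has mostly avoided this question. The formulas of Lauter and Moroianu \cite{lm} and of Loya \cite{loya} assume full ellipticity, that is, invertibility at the faces. Bunke \cite{bunke} achieves invertibility by smoothing perturbations, whose existence is obstructed. Monthubert and Nistor \cite{mn} replace the integer by a $K$-theory class. Hassell, Mazzeo and Melrose \cite{hmm} obtain a signature formula in codimension two. For the related quasi-fibered boundary metrics, Kottke and Rochon \cite{kr} prove Fredholm theorems in any depth under spectral assumptions at the intermediate strata. Theorem \ref{main} needs no such assumption. It gives the existence of the $L^2$ index, but we do not derive a formula for it.

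Full ellipticity on the hyperfaces is also a hypothesis of the cobordism invariance theorem of \cite{mor}, by which the indices of the $D_j$ add up to zero. In Theorem \ref{cob} we remove it for operators satisfying (\ref{dt}). The sum of the indices is replaced by the signature of a finite-dimensional Hermitian form at infinity.

Let us explain the difficulty. At the scale $r\sim e^s$ the manifold looks like a polyhedral cone, whose strata are coupled through the zero-energy solutions on the faces. These couplings depend on $s$, sometimes only like $s^{-1/2}$. If they oscillated, however weakly, they could make the solutions on the next face rotate forever. One step further, this would act like a planar magnetic field of infinite flux, which has infinitely many zero modes. We therefore prove that all the couplings belong, up to negligible errors, to one \emph{Hardy field}, where nothing oscillates.

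The field is constructed in Section \ref{hardy}. We adapt van der Hoeven's method of transserial Hardy fields \cite{vdh2} to analytic functions, using the results of van den Dries, Macintyre and Marker \cite{dmm}. Sections \ref{tame}--\ref{res} contain an induction over the faces. The treatment of weights follows the familiar pattern of \cite{lmc}, and the final asymptotics rest on Levinson's theorem \cite{lev}.

\section{A Hardy field}\label{hardy}

A Hardy field is a field of germs at $+\infty$ of real functions of $s$ which is closed under differentiation. Its elements are eventually monotone, so a bounded element has a limit and an integrable derivative. We write $f^\dagger=f'/f$.

\begin{prop}\label{H}
There exists a real closed Hardy field $\cH\supset\R(s)$, closed under $\exp$, $\log$ and primitives, such that
\begin{enumerate}
\item $F(h_1,\ldots,h_m)\in\cH$ whenever $F$ is a real convergent power series and $h_1,\ldots,h_m\in\cH$ tend to $0$;
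\item if $\Lambda$ and $B$ are matrices over $\cH$, with $\Lambda$ diagonal and $B$ integrable, then all solutions of $y'=(\Lambda+B)y$ have entries in $\cH$.
\end{enumerate}
\end{prop}

\subsection{Review of transseries}
Let $\T$ be the field of grid-based transseries in $s$ \cite{vdh1}. Its elements are real series of monomials, each supported in a set
\begin{equation}\label{grid}
\{\fn\,\fm_1^{\alpha_1}\cdots\fm_p^{\alpha_p};\ \alpha\in\mathbb{N}^p\}
\end{equation}
with $\fm_1,\ldots,\fm_p$ infinitesimal. The monomials arise from real power products of $\ell_0=s$, $\ell_{j+1}=\log\ell_j$ by iterating $\varphi\mapsto e^\varphi$, where all monomials of $\varphi$ are infinite. The ordered differential field $\T$ is real closed, and closed under $\exp$, $\log$ and integration.

We use the asymptotic relations $\prec,\asymp,\sim$. If $f\prec g\not\asymp1$ then $f'\prec g'$. An element is \emph{integrable} if it is the derivative of an infinitesimal. By \cite[Chapter 7]{vdh1} and the cyclic vector lemma, a homogeneous linear differential system of size $n$ over $\T$ has $n$ independent formal solutions $ve^{i\varphi}$, where $v\in\T[i]^n$ and $\varphi\in\T$ is zero or infinite.

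Call a subfield $\cK\supset\R$ of $\T$ \emph{analytic} if it is closed under roots of positive elements and under substitution of infinitesimals in convergent power series. Let $\cK\langle z\rangle$ be the analytic subfield generated by $\cK$ and $z$. A \emph{realization} of $\cK$ is an order-preserving embedding $\iota$ of $\R$-algebras into the $C^1$ germs at $+\infty$ which commutes with these substitutions. We need three facts from \cite[Sections 2, 3 and 5]{dmm}.
\begin{enumerate}
\item[(a)] Analytic subfields are elementary substructures of $\T$, and models of the o-minimal theory of $\R$ with restricted analytic functions. A formula with parameters $p\in\cK^m$ holds if and only if it holds in $\R$ at $\iota p(s)$ for all large $s$.
\item[(b)] Let $z\in\T\setminus\cK$. If a $C^1$ germ $\tilde z$ compares with each $\iota b$, $b\in\cK$, as $z$ compares with $b$, then $\iota$ extends to $\cK\langle z\rangle$ with $\iota z=\tilde z$.
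\item[(c)] If $\cK$ is closed under truncation of series and contains all proper truncations of $z$, then $\cK\langle z\rangle$ is closed under truncation.
\end{enumerate}

\subsection{Construction}
\begin{pf*}{Proof of Proposition \ref{H}.}
Consider analytic subfields $\cK\ni s$ closed under truncation, differentiation and $\log$, with a realization which fixes $s$ and commutes with the last two operations. An example is $\R\langle\ell_0,\ell_1,\ldots\rangle$. Choose a maximal pair $(\cK,\iota)$ and set $\cH=\iota\cK$. By the chain rule, an extension of $\iota$ commutes with differentiation as soon as it does so on generators.

First, $\cK$ is closed under $\exp$. By truncation it suffices to treat a monomial $\fm=e^\varphi$ with $\varphi\in\cK$. If $\fm\notin\cK$, then $\varphi-\log b$ is infinite for all positive $b\in\cK$, so (b) applies with the germ $e^{\iota\varphi}$. The monomials of $\cK\langle\fm\rangle$ are $\fn\fm^q$ with $\fn\in\cK$ and $q\in\mathbb{Q}$, so this field is closed under $\log$. With (c), this contradicts maximality.

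The main point is the following claim: \emph{if $y\in\T^n$ solves}
\begin{equation}\label{sys}
y'=(\Lambda+B)y+f,\qquad \Lambda=\operatorname{diag}(\lambda_j),
\end{equation}
\emph{with $\Lambda,B,f$ over $\cK$ and $B$ integrable, then $y\in\cK^n$.} We prove it first for $\Lambda=B=0$, which shows that $\cK$ is closed under integration, and then in general. The argument is the same, and in both cases we know that $e^{\int\lambda_j}\in\cK$. Suppose $y\notin\cK^n$. Let $I$ be the shortest initial segment of the support of $y$ for which the truncation $y_I$ is not in $\cK^n$.

\emph{Step 1: $I$ has no smallest element.} Suppose $\fm$ is one. The part $v$ of $y$ with monomials $\preceq\fm$ solves (\ref{sys}) with another $f\in\cK^n$. Choose $j$ with $v_j\asymp\fm$. Then $b=(Bv)_j/v_j$ is integrable. With $\int b\prec1$, the element $q=v_je^{-\int\lambda_j-\int b}$ satisfies $q'=f_je^{-\int\lambda_j-\int b}$. If $q\asymp1$ then $\fm\in\cK$. Otherwise $q'\asymp g$ for some $g\in\cK$. Choose $p$ with $\log|q|\succ\ell_p$. Then
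\[1\prec q^\dagger/\ell_p'\prec(\log|q|)^2,\]
so $\log|g/\ell_p'|\sim\log|q|$ and $q\asymp g/(g/\ell_p')^\dagger\in\cK$. Again $\fm\in\cK$. Thus $y_I\in\cK^n$, a contradiction.

\emph{Step 2: reduction to one scale.} Take a decreasing cofinal sequence in $I$, written as in (\ref{grid}). Pass to a subsequence along which each $\alpha_j$ is constant or strictly increasing. Let $\fm$ and $\fm\delta$ be its first two terms, so that $\fm,\delta\in\cK$. Let $\fD$ be the group of monomials lying between $\delta^N$ and $\delta^{-N}$ for some $N$. Write $\T_\fD$ for the series supported in $\fD$, and $\cK_\fD=\cK\cap\T_\fD$. Call a series \emph{flat} if it is $\prec\delta^N$ for all $N$. By the choice of the sequence,
\[(y-y_{\succ\fm})/\fm=z+\text{flat},\qquad z\in\T_\fD^n\setminus\cK^n,\]
and $z$ has truncations $z_N\in\cK_\fD^n$ with $z-z_N\prec\delta^N$.

The derivation $\eth g=-g'/\delta^\dagger$ preserves each relation $g\prec\delta^N$ for $N\geq1$. It also preserves $\T_\fD$. Indeed, pick $\ell_p\in\fD$. The derivation $g\mapsto g'/\ell_p'$ maps into $\T_\fD$ those power products of the $\ell_j$ which lie in $\fD$. Moreover $e^\varphi\in\fD$ implies $\varphi\in\T_\fD$. By induction on the number of exponentials, this derivation preserves $\T_\fD$, and $\eth$ is its quotient by an element of $\T_\fD$.

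The vector $(y-y_{\succ\fm})/\fm$ solves a system like (\ref{sys}) for the derivation $\eth$, now with $B\prec1$. If $1/\lambda_j$ is flat in this system, then $z_j$ is a truncation of $-f_j/\lambda_j$, so $z_j\in\cK$. In the other rows we discard the flat terms. After renaming the coefficients, every $z_j\notin\cK$ satisfies
\begin{equation}\label{red}
\eth z_j=\lambda_jz_j+(Bz)_j+f_j,
\end{equation}
with coefficients in $\cK_\fD$ and $B\prec1$.

\emph{Step 3: independent coordinates.} Choose a minimal subtuple $w=(w_1,\ldots,w_d)$ of $z$ with $\cK_\fD\langle w\rangle=\cK_\fD\langle z\rangle$. Then $z=\Phi(w)$ for a map $\Phi$ definable over $\cK_\fD$. We take its parameters independent over $\R$. By o-minimality, $\Phi$ is then $C^1$ near $w$, jointly with the parameters. Replace $w$ by the $d$ coordinates which give the largest minor of the Jacobian of $\Phi$. By the inverse function theorem and Cramer's rule, the entries of the new Jacobian at $w$ are bounded by $1$.

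All of this takes place in $\T_\fD$, so the neighborhoods involved can be taken to be boxes of radius $\delta^{N_0}$ centered at truncations. On such a box around $w$, (\ref{red}) reads
\begin{equation}\label{wz}
\eth w=\Lambda w+g(w),
\end{equation}
where $g$ is definable over $\cK_\fD$ and has an infinitesimal Lipschitz constant. The truncations $w^N$ taken from $z_N$ solve (\ref{wz}) up to $O(\delta^{N-C})$, with $C$ independent of $N$.

We note that $w_j\notin\cK\langle w_1,\ldots,w_{j-1}\rangle$. To see this, set $L=\cK_\fD\langle w_1,\ldots,w_{j-1}\rangle$. Consider the series whose part in each coset of $\fD$ is a monomial of $\cK$ times an element of $L$. They form an analytic subfield, because by Taylor's formula each such part of a product, inverse, root or power series is a finite sum of terms of the same kind. This subfield contains $\cK$ and $L$, and it meets $\T_\fD$ in $L$, which does not contain $w_j$.

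\emph{Step 4: realization.} By (a), equation (\ref{wz}) becomes a differential equation for germs. Use $x=-\log\iota\delta$ as variable, so that $\eth=d/dx$, and omit $\iota$. Each $\lambda_j$ either tends to $-\infty$ or is bounded below. For $M$ and then $x_0$ large, $\eth-\lambda_j$ has a right inverse of norm at most $1$ for the norm $\sup_{x\ge x_0}e^{Mx}|\cdot|$. One integrates from $x_0$ in the first case and from $\infty$ in the second. The contraction principle gives a solution $\tilde w=w^{M+C}+O(e^{-Mx})$.

For $M'>M$, the difference $v=\tilde w-w^{M'+C}$ satisfies a linear equation
\[\eth v=(\Lambda+o(1))v+O(e^{-M'x}).\]
Prescribe, at a large value of $x$, the components for which $\lambda_j\to-\infty$. By the same contraction, the equation then has only one solution which is $O(e^{-Mx})$, and it has one which is $O(e^{-M'x})$. Hence $v=O(e^{-M'x})$ for every $M'$.

Now extend $\iota$ by $w_j\mapsto\tilde w_j$, one coordinate at a time. The field $\cK\langle w_1,\ldots,w_{j-1}\rangle$ is closed under truncation by (c) and does not contain $w_j$. Therefore $w_j-b$ is not flat for any $b$ in this field. Its sign is decided by $w_j^N$ for large $N$, so (b) applies. By (\ref{wz}), $\cK\langle w\rangle$ is closed under differentiation and the extension commutes with it. There are no new monomials, so the field is closed under $\log$. This contradicts maximality and proves the claim.

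Finally, let $ve^{i\varphi}$ be a formal solution of $y'=(\Lambda+B)y$, and let $v_j$ be a largest component of $v$. Then $\varphi'=\operatorname{Im}((Bv)_j/v_j-v_j^\dagger)$ is integrable, so $\varphi=0$. Thus there is a fundamental system in $\T^n$. By the claim it lies in $\cK^n$, and its image under $\iota$ proves (2).
\end{pf*}

\section{Tame families of operators}\label{tame}

All Hilbert spaces below are separable. Functions of auxiliary parameters are weakly measurable and carry the supremum norm.

\subsection{Tame functions}
A bounded function $a$ from $\R$ to a complex Banach space is \emph{tame} if for every $N$
\[a(s)=F(h_1(s),\ldots,h_m(s))+O(s^{-N}),\qquad s\to+\infty,\]
for some $h_j\in\cH$ tending to $0$ and some holomorphic germ $F$ at $0\in\C^m$. A tame function has a limit. Tameness is preserved by forming tuples, by adjoints, and by holomorphic maps defined near the limit, such as products and inverses. A scalar function is tame exactly when, for each $N$, it agrees up to $O(s^{-N})$ with a bounded element of $\cH[i]$.

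A \emph{rate} is an integrable $\eta\in\cH$ with $\eta\ge s^{-2}$. Since $s\eta^\dagger$ is bounded, $\eta(s+\tau)\le C\eta(s)$ for $|\tau|\le s/2$. For functions of $s$ and $\theta\in[0,1]$ we abbreviate
\[O(\varpi):=O\bigl(\theta\eta(s)+\theta^2+s^{-4}\bigr)\quad\text{for some rate }\eta.\]
A tame function satisfies $a(s+\theta)-a(s)=O(\varpi)$. A function $g$ is \emph{regular} if for every $N$ it equals $(1+O(s^{-N}))g_N$, with $0<g_N\in\cH$ and $g_N^\dagger$ bounded.

\begin{lem}\label{shift}
Let $\epsilon>0$. If $a$ is tame, then $e^{-\epsilon|\tau|}a(s+\tau)$ is tame with values in the bounded functions of $\tau\in\R$. If $g\ge0$ is regular and nondecreasing, the same holds for $e^{-\epsilon\tau}g(s-\tau)/g(s)$, $\tau\ge0$.
\end{lem}
\begin{pf}
The range $|\tau|\ge s^{1/4}$ contributes $\Oi$. A bounded $h\in\cH$ has $sh'\to0$, hence $h^{(n)}=O(s^{-n})$. So the first assertion follows from Taylor's formula in $\tau$. For the second we may take $g\in\cH$. With $h=g^\dagger$,
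\[g(s-\tau)/g(s)=e^{-\tau h(s)}\exp\int_0^\tau(h(s)-h(s-\sigma))\,d\sigma.\]
To any order in $1/s$, the last factor is a polynomial in $\tau$ with tame coefficients, up to an error growing polynomially in $\tau$. Also $e^{-\tau(z+\epsilon/2)}$ is holomorphic in $z$ near $\lim h\ge0$ for the supremum norm.
\end{pf}

\subsection{Multipliers and dilations}
On $\hat F_I\times(0,\infty)^I$ we have $D=\sum_{j\in I}c_j\partial_{t_j}+D_I$, and $D_I$ is again of Dirac type at infinity. All these operators are essentially self-adjoint, since the metrics are complete and the symbols bounded. Everything that follows applies to each face $F_I$ in place of $X$. Its variables are the $t_j$ with $j\notin I$. The $c_j$ with $j\in I$ are globally defined on it and anticommute with $D_I$; we call them \emph{external}.

A \emph{multiplier} is a sum $f=\sum_Af_A(t)\prod_{j\in A}c_j$. Here $f_A$ is smooth on the closed orthant, satisfies $|\partial^\alpha f_A|\le C_\alpha\prod(1+t_j)^{-\alpha_j}$, and vanishes on $\{t_j=0\}$ for each non-external $j\in A$. Multipliers form a $*$-algebra acting on $L^2$, which we norm by the $C^1$ norms of the coefficients. We write $f_s(t)=f(e^{-s}t)$. A multiplier at scale $s$ is also one, of no larger norm, at every smaller scale. It is \emph{annular} if its support is compact and misses $t=0$.

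Scalar cut-off functions $\phi$ will be even in each $t_j$, so that $e^s[D,\phi_s]$ is a multiplier at scale $s$. Fix a nonincreasing $\chi(r)$, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$, such that
\[\partial_s\chi_s^2=\psi_s^2\]
with $\chi$ and $\psi$ smooth. Set $\kappa_s=\chi_{s+1}-\chi_s$.

Let $V_s$ be the unitary group of dilations, given on each cell $F_I\times(0,\infty)^I$ by $V_su(x,t)=e^{-|I|s/2}u(x,e^{-s}t)$. Thus $V_sfV_{-s}=f_s$ and $V_{-s}=e^{sZ}$, where $Z=\sum_{j\in I}(t_j\partial_{t_j}+\frac12)$ on the cell. The next lemma is a form of the virial identity.

\begin{lem}\label{vir}
Let $\phi(r)$ and $\phi^+(r)$ be real, compactly supported and constant near $0$, with $\phi^+=1$ on $[1,e]\cdot\supp\phi$. If $Du=Dv=0$ near $\supp\phi_s^+$, then for $0\le\theta\le1$
\[\langle\phi_sV_{-\theta}u,v\rangle=\langle(\phi_s+\tfrac\theta2\partial_s\phi_s)u,v\rangle+O(\theta^2)\|u\|\|v\|,\]
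uniformly in $s$, the norms being taken on $\supp\phi_s^+$.
\end{lem}
\begin{pf}
By (\ref{dt}), $\|\partial_{t_j}w\|\le\|Dw\|$ on the full cylinder $\hat H_j\times\R$. Applying this to $w=t_j\phi_s^+u$ gives $\|Z(\phi^+_su)\|\le C\|u\|$, and similarly $\|Z(\phi_sv)\|\le C\|v\|$. This bounds the second derivative in $\theta$ of $\langle V_{-\theta}\phi_s^+u,\phi_sv\rangle$. For the first derivative let $S=\sum t_jc_j$. Then $DS+SD=-2Z$ and $S^*S=r^2$, so
\[\langle\phi_sZu,v\rangle=-\tfrac12\langle Su,[D,\phi_s]v\rangle=-\tfrac12\langle r(\partial_r\phi_s)u,v\rangle=\tfrac12\langle(\partial_s\phi_s)u,v\rangle.\]
\end{pf}

\subsection{Frames}
To compare different scales, we parametrize sections by a fixed Hilbert space. A \emph{frame} is a bounded family of operators $J_s:\fh\to L^2(\hX)$, $s\in\R$, where $\fh$ depends on $J$. Only large $s$ matters. Set
\[\Delta_\theta J_s=V_{-\theta}J_{s+\theta}-J_s,\]
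and note that $\Delta_\theta(f_sJ_s)=f_s\Delta_\theta J_s$. Two frames $J,J'$ are \emph{compatible} if for every $\epsilon>0$, with $\sigma=\min(s,s+\tau)$,
\begin{align}
&e^{-\epsilon|\tau|}J_s^*f_\sigma J'_{s+\tau}\quad\text{is tame},\label{c1}\\
&e^{-\epsilon|\tau|}J_s^*f_\sigma\Delta_\theta J'_{s+\tau}=O(\varpi),\label{c2}
\end{align}
and the same holds with $J,J'$ exchanged. Both expressions are viewed as functions of $s$ whose values are maps of $(\tau,f)$, linear in the multiplier $f$. The norm is the supremum over $\tau\in\R$ and $\|f\|\le1$. Condition (\ref{c2}) says that the frames follow the dilations up to an integrable error.

The \emph{span} of a set of frames is its closure under the following operations:
\begin{enumerate}
\item[(i)] forming $(J,J')$ on $\fh\oplus\fh'$;
\item[(ii)] passing to $f_sJ_{s+c}\,a(s)+\Oi$, with $c\in\R$, $f$ a multiplier and $a$ tame;
\item[(iii)] passing to $v\mapsto\int_0^\infty e^{-\epsilon l}J_{s-l}\,v(l)\,dm(l)$ on $L^2(m;\fh)$, where $\epsilon>0$ and $m$ is Lebesgue measure or counting measure on $\mathbb{N}$.
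\end{enumerate}
These operations preserve compatibility with a given frame. For (i) and (ii) this follows from the properties of tame functions. For (iii), Lemma \ref{shift} shows that (\ref{c1}) and (\ref{c2}) persist uniformly in $l$ when $J_s$ is replaced by $J_{s-l}$. The cost is an arbitrarily small exponential factor in $l$, which the weight absorbs.

Let $\cJ$ be the span of a set of mutually compatible frames. A family of operators on $L^2(\hX)$ is \emph{$\cJ$-tame} if
\[T_s=J_sa(s)J_s^*+\Oi,\qquad J\in\cJ,\quad a\text{ tame}.\]
Such families form a $*$-algebra, stable under multipliers, and they map frames in $\cJ$ to frames in $\cJ$. If $1+T_s$ is uniformly invertible, then so is $1+aJ^*J$, and
\begin{equation}\label{inv}
(1+T_s)^{-1}=1-J(1+aJ^*J)^{-1}aJ^*+\Oi
\end{equation}
differs from $1$ by a $\cJ$-tame family.

\subsection{The inductive statement}
We shall choose one frame $\mathbf e$ on each face. Given the choices on the proper faces of $X$, let $\cJ_\infty(X)$ be the span of the frames
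\begin{equation}\label{gen}
f_s(J_s\otimes U_s),\qquad J\in\cJ(H_j),\quad\supp f\subset\{t_j\ge\delta\}\text{ for some }\delta>0,
\end{equation}
where $U_s$ is the unitary dilation of $L^2(\R)$ in the variable $t_j$. Let $\cJ(X)$ be the span of $\cJ_\infty(X)$ and the frame $\mathbf e$ of $X$.

\begin{prop}\label{ind}
The frames $\mathbf e$ can be chosen so that on every face
\begin{enumerate}
\item[(A)] any two frames in $\cJ$ are compatible;
\item[(B)] $(e^sD-i)^{-1}$ is $\cJ$-tame;
\item[(C)] $\mathbf e_s$ is supported in $\{r\le2e^s\}$, and there are $K\in\cJ_\infty$ and $b(s,l)$, $l\in\mathbb{N}$, such that for every $\epsilon>0$, uniformly in $l$, the function $e^{-\epsilon l}b(s,l)$ is tame and
\[\kappa_{s-l}\mathbf e_s=K_{s-l}\,b(s,l)+e^{\epsilon l}\Oi.\]
\end{enumerate}
\end{prop}

The proof occupies the next three sections. We call $X$ the face under consideration and assume the proposition on all its proper faces. If there are none, then $\cJ_\infty=0$ and an orthonormal basis of $\ker D$ serves as $\mathbf e$. Theorem \ref{main} is proved along the way, in Proposition \ref{fred}.

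\section{The Fredholm property}

\begin{lem}\label{comp}
Any two frames in $\cJ_\infty(X)$ are compatible. Any frame satisfying (C) is compatible with all of them.
\end{lem}
\begin{pf}
On the cylinder over $H_j$, a multiplier is a function of $t_j$ with values in the multipliers of $H_j$. Moreover $\Delta_\theta(J\otimes U)=(\Delta_\theta J)\otimes U$. So two frames (\ref{gen}) with the same $j$ are compatible, by (A) for $H_j$.

Each of the operations (i)--(iii) on $J$ amounts to such operations on frames (\ref{gen}). For (iii), insert at scale $s-l$ a cut-off in $t_j$ which equals $1$ on $\supp f_s$. Hence $\cJ_\infty(X)$ is spanned by the frames $f_s(\mathbf e^I_s\otimes U_s^{\otimes I})$ with $I\ne\emptyset$, where $\mathbf e^I$ is the frame chosen on $F_I$ and $f$ is supported where all $t_j$, $j\in I$, are bounded below. We say that these have type $I$.

If $I\cap I'\neq\emptyset$, frames of types $I$ and $I'$ come from a common hyperface and are compatible. Otherwise we use descending induction on $I$. A frame of type $I'$ at scale $s$ is supported where the radial function of $F_I$ is at least $\delta e^s$. In (\ref{c1}) and (\ref{c2}) we may therefore decompose $\mathbf e^I$ as in (C), and only the terms with $l\le|\tau|+C$ contribute. Each term is a frame spanned by types strictly containing $I$, times a tame coefficient of subexponential growth in $l$. The induction hypothesis and Lemma \ref{shift} give compatibility. The same argument with $I=\emptyset$ proves the last assertion.
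\end{pf}

\begin{lem}\label{cyl}
Let $R^j_s=(e^sD-i)^{-1}$ on the full cylinder $\hat H_j\times\R$. If the multipliers $f,f'$ are supported in $\{t_j\ge\delta\}$, then $f_sR_s^jf'_s$ is $\cJ_\infty$-tame.
\end{lem}
\begin{pf}
Conjugate by $U_s$ and take the Fourier transform in $t_j$. With $\nu=(1+\xi^2)^{1/2}$ and $R=(e^sD_j-i\nu)^{-1}$, the operator $R_s^j$ becomes
\[\frac{R+R^*}2+\frac{1+\xi c_j}{2\nu}(R-R^*).\]
Write $\nu=e^l\mu$ with $l\in\mathbb{N}$ and $1\le\mu<e$. By (B), $(e^sD_j-i)^{-1}=JaJ^*+\Oi$. The resolvent identity gives, uniformly in $\xi$,
\[R=e^{-l}J_{s-l}\,b(s-l,\mu)J_{s-l}^*+\Oi,\qquad b=(1-i(\mu-1)aJ^*J)^{-1}a.\]
In the frame $\sum_le^{-l/4}J_{s-l}v_l$ the coefficient is $e^{-l/2}b(s-l,\mu)$. By Lemma \ref{shift}, it is tame uniformly in $\xi$.
\end{pf}

Compactly supported sections are dense in $W_\beta$, so the annihilator of $DW_\beta$ is $\ker_{1-\beta}D$. When $D$ is Fredholm on $W_\beta$, we choose $G:L^2_{\beta-1}\to W_\beta$ with
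\begin{equation}\label{G}
DG=1-\Pi,\quad GD=1-\Pi',\qquad
\Pi=\sum\langle\cdot,v_a\rangle\varphi_a,\quad\Pi'=\sum\langle\cdot,\varphi'_b\rangle u_b.
\end{equation}
Here $(v_a)$ and $(u_b)$ are bases of $\ker_{1-\beta}D$ and $\ker_\beta D$, and $(\varphi_a)$, $(\varphi'_b)$ are smooth compactly supported dual systems.

\begin{prop}\label{fred}
For $\beta$ outside a closed discrete set $\Sigma$,
\begin{enumerate}
\item $D:W_\beta\to L^2_{\beta-1}$ is Fredholm;
\item if $u\in W_\beta$ and $Du$ has compact support, then $\|1_{r\ge e^s}u\|_{L^2_\beta}=\Oi$;
\item $e^{-s}f_sGf_s'$ is $\cJ_\infty$-tame if $f,f'$ are annular, and also if they are compactly supported and $0<\beta<1$.
\end{enumerate}
\end{prop}
\begin{pf}
Call a bounded operator $\Xi$ with values in $L^2_\beta$ \emph{residual} if $\|1_{r\ge e^s}\Xi\|=\Oi$. This property survives composition on the left with operators bounded on both $L^2_\beta$ and $L^2_{\beta-\delta}$, for some $\delta>0$.

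Choose annular cut-offs $\phi^j,\tilde\phi^j$ supported in $\{t_j>0\}$, with $\tilde\phi^j=1$ on $\supp\phi^j$ and $\sum_j\int_\R\phi^j_\sigma\,d\sigma=1$ for $t\ne0$. Let $Q$ be the sum of an interior parametrix and of $\sum_j\int_0^\infty e^\sigma\tilde\phi^j_\sigma R^j_\sigma\phi^j_\sigma\,d\sigma$. Up to a compactly supported operator,
\[QD=1-\int_0^\infty T_\sigma\,d\sigma,\qquad
T_\sigma=\sum_j\tilde\phi^j_\sigma R^j_\sigma\bigl(e^\sigma[D,\phi^j_\sigma]-i\phi^j_\sigma\bigr).\]
Each $T_\sigma$ is compact by Rellich's lemma. By Lemma \ref{cyl}, the families $T_\sigma$ and $\sum_j\tilde\phi^j_\sigma R^j_\sigma\phi^j_\sigma$ are represented in one frame $K\in\cJ_\infty$ by tame coefficients $a$ and $q$. We can take $K$ with annular support, and $K_\sigma=0$ for $\sigma<0$. The operator $\bK v=\int K_\sigma v(\sigma)\,d\sigma$ is bounded from $e^{\beta\sigma}L^2(\R;\fh)$ to $L^2_\beta$ for every $\beta$. Modulo residual operators,
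\[QD=1-\bK a\bK^*,\qquad Q=\bK qe^\sigma\bK^*.\]

The operator $a\bK^*\bK$ acts by $v\mapsto\int A(\sigma,\tau)v(\sigma+\tau)\,d\tau$, where $A(\sigma,\tau)=a(\sigma)K_\sigma^*K_{\sigma+\tau}$ is tame in $\sigma$ and vanishes for large $|\tau|$. Let $A_\infty(\tau)$ be its limit and set
\[\hat A(\zeta)=\int A_\infty(\tau)e^{\zeta\tau}d\tau.\]
The product $A_\infty(\tau)A_\infty(\tau')$ is the norm limit of $a(s)K^*_{s-\tau}T_sK_{s+\tau'}$, so it is compact. Therefore the entire function $\hat A^2$ takes compact values. By the Riemann--Lebesgue lemma it tends to $0$ at infinity in each vertical strip. By the analytic Fredholm theorem, $1-\hat A^2$ is invertible outside a finite subset of each such strip. Let $\Sigma$ be the set of real parts of the exceptional points.

Fix $\beta\notin\Sigma$. Then $1-\hat A$ is uniformly invertible on the line $\operatorname{Re}\zeta=\beta$. Replace $A(\sigma,\cdot)$ by $A_\infty$ for $\sigma<s_0$, and call the resulting operator $\bA$. For $s_0$ large, $\bB=(1-\bA)^{-1}$ exists on $e^{\beta\sigma}L^2$. Conjugation by $e^{\delta|\sigma-s|}$ changes $\bA$ by $O(\delta)$. So for some $\delta_0>0$, $\bB$ is uniformly bounded on the spaces $e^{\beta\sigma-\delta|\sigma-s|}L^2$ with $0\le\delta\le\delta_0$. It follows that $G_0=(1+\bK\bB a\bK^*)Q$ maps compactly supported sections to $L^2_{\beta-\delta_0}$, and that
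\begin{equation}\label{par}
G_0D=1-\Xi,\qquad G_0=\bK\bB qe^\sigma\bK^*+\Xi',
\end{equation}
with $\Xi,\Xi'$ residual. This gives (2), and the estimate
\[\|1_{r\ge e^s}u\|_{L^2_\beta}\le C\|Du\|_{L^2_{\beta-1}}+\Oi\|u\|_{L^2_\beta}.\]
By local ellipticity, $D$ has closed range and finite-dimensional kernel on $W_\beta$. Since $\beta$ can be arbitrarily large, every $\ker_{\beta'}D$ is finite-dimensional, and hence so is the cokernel. This proves (1).

By (\ref{par}), $G-G_0=\Xi G-G_0\Pi$ is residual. Under either hypothesis of (3), residual operators contribute $\Oi$ to $e^{-s}f_sGf'_s$. Put $\sigma=s+\tau$, and let $\bA_s,\bB_s,q_s$ denote the operators in the variable $\tau$, conjugated by $e^{\beta\tau}$ so that they act on $L^2$. Then
\[e^{-s}f_sGf_s'=J_s\bB_sq_sJ_s'^*+\Oi,\]
where
\[J_sv=f_s\!\int e^{\beta\tau}K_{s+\tau}v(\tau)\,d\tau,\qquad
J'_sv=f_s'^*\!\int e^{(1-\beta)\tau}K_{s+\tau}v(\tau)\,d\tau.\]
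These frames remain in $\cJ_\infty$ when $v$ is replaced by $e^{\delta|\tau|}v$ for small $\delta$. Set $L_\delta=e^{-\delta|\tau|}L^2$. By Lemma \ref{shift} applied to $q$, it remains to show that $\bB_s:L_\delta\to L_0$ is tame for small $\delta>0$.

Let $\bA_s^0$ be the convolution operator with frozen kernel $A(s,\cdot)$, conjugated in the same way. Then $\bB^0_s=(1-\bA_s^0)^{-1}$ is tame on each $L_\delta$. By Lemma \ref{shift} and its proof, $\bA_s-\bA^0_s$ is tame and $O(1/s)$ from $L_\delta$ to $L_{\delta'}$ whenever $\delta'<\delta$. Hence in
\[\bB_s=\sum_{n<N}\bB_s^0\bigl((\bA_s-\bA_s^0)\bB_s^0\bigr)^n+\bB_s\bigl((\bA_s-\bA_s^0)\bB_s^0\bigr)^N\]
the sum is tame from $L_\delta$ to $L_0$, and the last term is $O(s^{-N})$.
\end{pf}

\section{Solutions of polynomial growth}

To continue the induction we must describe the solutions on $\hX$ precisely. Fix $\beta_-<\beta_+$ outside $\Sigma$.

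\begin{prop}\label{sol}
There are $n$-tuples of sections $E(s)$, a tame matrix $M(s)$, and a linear map $u\mapsto y_u$ from $\ker_{\beta_+}D$ to the solutions of $y'=My$, with kernel $\ker_{\beta_-}D$, such that:
\begin{enumerate}
\item $\psi_sE(s):\C^n\to L^2$ is isometric, and $f_sE(s)\in\cJ_\infty$ for annular $f$;
\item if $y_u\ne0$ and $f$ is annular, then $f_su=f_sE(s)y_u(s)+\Oi|y_u(s)|$;
\item for every $N$ there is a bounded matrix $M_N$ over $\cH[i]$, with $M_N-M_N^*$ integrable, such that every solution of $y'=My$ equals $y_N+O(s^{-N})|y|$, where $y_N\in\cH[i]^n$ and $y_N'=M_Ny_N$;
\item every space of solutions of $y'=My$ has a basis for which the vectors $y/|y|$ converge to linearly independent limits.
\end{enumerate}
\end{prop}
\begin{pf}
Let $G_\pm,\Pi_\pm,\Pi'_\pm$ be as in (\ref{G}) for the weights $\beta_\pm$. Let $\cS$ be the finite-dimensional space of those $u\in W_{\beta_+}$ for which $Du$ lies in the sum of the ranges of $\Pi_+$ and $\Pi_-$. The formula
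\[pu=u-\Pi_-'u-G_-Du\]
defines a projection of $\cS$ with kernel $\cS\cap L^2_{\beta_-}$. Let $n$ be the dimension of its range $\cS_0$. For $u\in\cS$ and large $s$,
\[[D,\chi_s^2]u=D(\chi_s^2u)-Du=-D((1-\chi_s^2)u).\]
Applying $G_-$ to the middle expression and $G_+$ to the last, we get $(G_--G_+)[D,\chi_s^2]u=pu$. Now $[D,\chi_s^2]=-r^{-2}S\psi_s^2$, and $G_--G_+$ maps compactly supported sections into $\cS$. Thus
\[\Theta_s=-p(G_--G_+)r^{-2}S\psi_s:L^2\to\cS_0\]
satisfies $\Theta_s(\psi_su)=u$ for $u\in\cS_0$.

For annular $f$, the family $f_s\Theta_s$ is $\cJ_\infty$-tame. Without the factor $p$ this is Proposition \ref{fred}(3). The term containing $1-p$ has norm $O(e^{-\beta_-s})$ as a map into $\cS\cap L^2_{\beta_-}$. By Proposition \ref{fred}(2), it is $\Oi$ after multiplication by $f_s$.

In particular, $\psi_s\Theta_s=JaJ^*+\Oi$ is an idempotent of rank $n$. Therefore the frame $\psi_s\Theta_sJ_s$ has $n$ singular values bounded below. Its Gram operator converges, so there is a fixed $n$-dimensional subspace of $\fh$ on which it is bounded below. Restricting $\Theta_sJ_s$ to this subspace gives a basis $E(s)$ of $\cS_0$. Its Gram matrix for the weight $\psi_s^2$ is uniformly invertible, and $f_sE(s)\in\cJ_\infty$ for annular $f$.

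By (\ref{c1}), $E(s+\theta)=E(s)T(s,\theta)$ with $T$ tame and invertible, uniformly for $|\theta|\le1$. Choose a smooth matrix function $k$ supported in $(-1,1)$ for which $\int T(\infty,\theta)k(\theta)\,d\theta$ is invertible. Replace $E(s)$ by $\int E(s+\theta)k(\theta)\,d\theta$, and normalize by the inverse square root of the Gram matrix. Then (1) holds, $E$ is differentiable in $s$, and $E'=-EM$ with $M$ tame.

Define $y_u$ by $pu=E(s)y_u(s)$, so that $y_u'=My_u$. For the frame $\Psi_s=\psi_sE(s)$, Lemma \ref{vir} gives
\[\Psi_s^*\Delta_\theta\Psi_s=\theta\bigl(\tfrac12E^*(\partial_s\psi_s^2)E-M\bigr)+O(\theta^2+s^{-4}).\]
The left-hand side is $O(\varpi)$ by (\ref{c2}), and the first matrix on the right is Hermitian. Taking $\theta=s^{-2}$, we find that $M-M^*=O(\eta)$ for some rate $\eta$. This is the fact which prevents the solutions from rotating.

For $N\ge2$, write $M=M_N+O(s^{-2N})$ with $M_N$ over $\cH[i]$. Since $\cH$ is real closed, a unitary matrix over $\cH[i]$ reduces the Hermitian part of $M_N$ to a diagonal matrix $\Lambda$. The derivative of this unitary matrix is integrable. So $y'=M_Ny$ is equivalent to a system as in Proposition \ref{H}(2). By that proposition and Levinson's theorem \cite{lev}, it has a fundamental matrix $We^{\int\Lambda}$ over $\cH[i]$, where $W$ has an invertible limit.

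We look for a fundamental matrix $W(1+Y)e^{\int\Lambda}$ of $y'=My$. The equations are
\[Y_{ab}'=(\lambda_a-\lambda_b)Y_{ab}+(P(1+Y))_{ab},\qquad P=W^{-1}(M-M_N)W=O(s^{-2N}).\]
Each germ $s^Ne^{\int(\lambda_a-\lambda_b)}$ is eventually monotone. We integrate from $\infty$ if it increases, and from a large $s_0$ otherwise. The contraction principle gives $Y=O(s^{-N})$, which proves (3). To obtain (4), order the germs $e^{\int\lambda_a}$ by size and take a basis in echelon form.

Finally, suppose $y_u\ne0$. Then $pu\notin L^2_{\beta_-}$, so $|y_u|^2e^{-2\beta_-s}$ is not integrable. It is asymptotic to an element of $\cH$, hence eventually larger than $s^{-2}$. Now (2) follows from Proposition \ref{fred}(2) applied to $u-pu$.
\end{pf}

\section{The resolvent at low energy}\label{res}

Take $\beta_+\ge1$ and $\beta_-\le-\beta_+-1$ outside $\Sigma$, and set $\cN=\ker_{\beta_+}D$. For $0\ne u\in\cN$ and large $s$, define
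\[g_u(s)=\|\chi_su\|,\qquad\mathbf e_u(s)=\chi_su/g_u(s).\]
The delicate case is that of a solution on the borderline of $L^2$. For instance, if $|u|\sim1/r$ on a planar end, then $g_u^2$ grows like $s$, and $\mathbf e_u$ has size $s^{-1/2}$ on the annulus $r\sim e^s$.

\begin{lem}\label{tip}
Let $u,v\in\cN$ be nonzero. Then $g_u$ is regular, the functions $y_u/g_u$ and $m=\langle\mathbf e_u,\mathbf e_v\rangle$ are tame, and $\langle\Delta_\theta\mathbf e_u,\mathbf e_v\rangle=O(\varpi)$.
\end{lem}
\begin{pf}
By Proposition \ref{sol} and the choice of $\beta_-$,
\[\partial_s\langle\chi_su,\chi_sv\rangle=\langle y_u,y_v\rangle+\Oi|y_u||y_v|+O(e^{-s}).\]
The errors can be integrated. Indeed, if $0<h\in\cH$ and $N>4$, a function which is $O(s^{-2N}h)$ has a primitive which is $O(s^{-N/2}\tilde h)$, where $\tilde h=1+\int_{s_0}^sh$. If $s^{-N}h$ is integrable, integrate from $\infty$. If not, then $\lim s\tilde h^\dagger\ge N-1$, so $(s^{-N/2}\tilde h)'\asymp s^{-N/2}h$ and we integrate from $s_0$.

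We may thus replace $y_u,y_v$ by the solutions in $\cH[i]^n$ from Proposition \ref{sol}(3), and $g_u^2$, $g_v^2$, $\langle\chi_su,\chi_sv\rangle$ by suitable primitives of $|y_u|^2$, $|y_v|^2$, $\langle y_u,y_v\rangle$. This changes $m$, $y_u/g_u$, $y_v/g_v$ and $\log g_u$ by arbitrarily high powers of $1/s$. The quotients $a=|y_u|/g_u$ and $b=|y_v|/g_v$ are bounded, because $M$ is. The first assertions follow.

We keep these replacements, and write $\langle y_u,y_v\rangle=\gamma|y_u||y_v|$ with $|\gamma|\le1$. Since $g_u^\dagger=a^2/2$, Lemma \ref{vir} gives
\[\langle\Delta_\theta\mathbf e_u,\mathbf e_v\rangle=\tfrac\theta2(\gamma ab-a^2m)+O(\theta^2+s^{-4}).\]
We must show that the element $\gamma ab-a^2m$ of $\cH[i]$ is integrable, and we may assume $a\ne0$. The derivative $m'=\gamma ab-\frac12(a^2+b^2)m$ is integrable, and
\begin{equation}\label{elim}
\gamma ab-a^2m=\frac{2a^2}{a^2+b^2}\,m'-\gamma\,\frac{ab}{a^2+b^2}\,(a^2-b^2).
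\end{equation}
So we may also assume $b\ne0$. With $\lambda_u=|y_u|^\dagger$ we have $a^\dagger=\lambda_u-a^2/2$, and similarly for $b$. The last term of (\ref{elim}) therefore equals
\[-\frac{2ab}{a^2+b^2}\,\gamma(\lambda_u-\lambda_v)+2\gamma\Bigl(\arctan\frac ab\Bigr)'.\]
The second summand is integrable since $a/b$ is monotone. For the first, the unit vector $\hat y_u=y_u/|y_u|$ has the integrable derivative $(M_N-\lambda_u)\hat y_u$, and likewise for $v$. Modulo integrable germs, $\gamma(\lambda_u-\lambda_v)$ thus equals $\langle(M_N-M_N^*)\hat y_u,\hat y_v\rangle$, which is integrable.
\end{pf}

\begin{pf*}{Proof of Proposition \ref{ind}.}
Extend a basis of $\ker_{\beta_-}D$ to a basis $(u_a)$ of $\cN$ whose nonzero vectors $y_{u_a}$ are as in Proposition \ref{sol}(4). Let $\mathbf e_s$ be the frame with columns $\mathbf e_{u_a}(s)$.

For $u=\sum x_au_a$ and large $s$ we have $\|\chi_su\|^2\ge c|x|^2$. By integrating over annuli we also have
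\[\|\chi_su\|^2\ge c\sum|x_a|^2\int_{s_0}^s|y_{u_a}|^2-C|x|^2.\]
Together these show that $\mathbf e_s^*\mathbf e_s$ is uniformly invertible.

For annular $f$, Proposition \ref{sol} gives
\begin{equation}\label{ann}
f_s\,u/g_u(s)=f_sE(s)\,y_u(s)/g_u(s)+\Oi\in\cJ_\infty.
\end{equation}
Apply this at scale $s-l$, and note that $\chi_s=1$ on $\supp\kappa_{s-l}$ for $l\ge2$. Since $e^{-\epsilon l}g_u(s-l)/g_u(s)$ is tame by Lemma \ref{shift}, we obtain (C).

For (A), Lemma \ref{comp} leaves only the pairs $\mathbf e_u,\mathbf e_v$. Let $\sigma\le s'$ be the two scales in (\ref{c1}) and (\ref{c2}). On $\supp\chi_\sigma$,
\[\mathbf e_u(s')=\frac{g_u(\sigma)}{g_u(s')}\,\chi_{s'}\Bigl(\mathbf e_u(\sigma)+\frac{\kappa_\sigma u}{g_u(\sigma)}\Bigr).\]
By (\ref{ann}) and Lemma \ref{shift}, this reduces us to $\tau=0$. Next write
\[f_s\mathbf e_u=f(0)\mathbf e_u+\sum_{l\ge0}(f_s-f(0))\kappa_{s-l}\mathbf e_u.\]
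Near $\supp\kappa_{s-l}$, the factor $f_s-f(0)$ is a multiplier at scale $s-l$ of norm $O(e^{-l}\|f\|)$. So the sum is controlled by (C) and Lemma \ref{comp}. The value $f(0)$ is a combination of products of external $c_j$, which are unitary and preserve $\cN$. We are left with $f=1$, which is Lemma \ref{tip}. This proves (A).

It remains to prove (B). From now on, tame means $\cJ$-tame. Let $L=e^sD-i$, and let $P=\mathbf e(\mathbf e^*\mathbf e)^{-1}\mathbf e^*$ be the orthogonal projection onto $\chi_s\cN$. Then $P$ is tame, and so is $LP$ by (\ref{ann}). Take $G$ for a weight $\beta\in(0,1)\setminus\Sigma$ and consider the tame family
\[Y=(1-P)\chi_se^{-s}G\chi_s(1-P).\]
The range of $\chi_s(1-P)$ is orthogonal to $\cN\supset\ker_{1-\beta}D$, so $\Pi$ kills it. Therefore $LY-\chi_s^2$ is tame. Similarly $(1-P)\chi_s\Pi'=0$. Since moreover $PD\chi_{s-1}=0$, we get
\[Ye^sD\chi_{s-1}=(1-P)\chi_{s-1}.\]

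Write $1-\chi_{s-1}=\sum\phi^j_s$, and choose $\tilde\phi^j=1$ on $\supp\phi^j$, both cut-offs being supported in $\{t_j\ge\delta\}$. The family
\[Q=Y\chi_{s-1}+\sum\tilde\phi^j_sR^j_s\phi^j_s\]
is tame by Lemma \ref{cyl}, and so is $1-LQ$. On the domain of $D$ we have $QL=1-T$, where
\[T=P\chi_{s-1}+Y\bigl(i\chi_{s-1}+e^s[D,\chi_{s-1}]\bigr)+\sum\tilde\phi^j_sR^j_s\,e^s[D,\phi_s^j].\]
Thus $T$ is tame, and $LT$ is a multiplier plus a tame family. It follows that $LT^2$ is tame, as are
\[(1-T^2)L^{-1}=(1+T)Q,\qquad LT^2L^{-1}=1-LQ-LTQ.\]
Since $\|L^{-1}\|\le1$, every $w$ satisfies $\|w\|\le\|(1-T^2)w\|+\|LT^2w\|$. Hence
\[\Omega=(1-T^2)^*(1-T^2)+(LT^2)^*LT^2\ge\tfrac12.\]
Both $\Omega-1$ and $\Omega L^{-1}$ are tame. By (\ref{inv}), $L^{-1}$ is tame.
\end{pf*}

This completes the induction. Proposition \ref{fred} now holds on every face, including $X$ itself, and Theorem \ref{main} is proved.

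\section{Cobordism invariance without full ellipticity}

Let $\beta>\frac12$, with $\beta$ and $1-\beta$ outside $\Sigma$. Set
\[\cV=\{u\in L^2_\beta;\ Du\in L^2_{-\beta}\}/W_{1-\beta},\qquad
\omega(u,v)=i\langle Du,v\rangle-i\langle u,Dv\rangle.\]
The Hermitian form $\omega$ is well defined on $\cV$, because compactly supported sections are dense in $W_{1-\beta}$. The pair $(\cV,\omega)$ depends only on the cylindrical ends, and hence only on the data on the hyperfaces. The existence of $D$ on all of $\hX$ restricts it as follows.

\begin{thm}\label{cob}
The space $\cV$ is finite-dimensional, and $\omega$ is nondegenerate of signature zero.
\end{thm}
\begin{pf}
Given Theorem \ref{main}, this is the classical argument with a Lagrangian subspace (compare \cite{lesch}). Consider $D$ as a map into $L^2_{-\beta}$. On the numerator of $\cV$, it has kernel $\ker_\beta D$ and range $(\ker_{1-\beta}D)^\perp$. On the denominator, it has kernel $\ker_{1-\beta}D$ and range $(\ker_\beta D)^\perp$. With $\mathcal L=\ker_\beta D/\ker_{1-\beta}D$ we get an exact sequence
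\[0\to\mathcal L\to\cV\to\overline{\mathcal L}{}^*\to0,\]
in which the last map is $u\mapsto\omega(u,\cdot)$. So $\mathcal L$ is isotropic and is perfectly paired with $\cV/\mathcal L$.
\end{pf}

\begin{rem}
Suppose, as in \cite{mor}, that each $D_j$ is fully elliptic. It is then Fredholm, with rapidly decaying kernel \cite{lm}. For $\frac12<\beta<1$, extend each $\varphi\in\ker D_j$ constantly in $t_j$ and cut it off near $t_j=0$. This embeds the orthogonal sum of the spaces $(\ker D_j,\langle ic_j\cdot,\cdot\rangle)$ isometrically in $\cV$.

The embedding is onto. Given $u$ in the numerator of $\cV$, its projection $a_j(t_j)$ on $\ker D_j$ has derivative in $t_j^{-\beta}L^2$ at infinity, so it has a limit. After subtracting these limits, $a_j\in t_j^{1-\beta}L^2$ by Hardy's inequality. On the full cylinder, $D$ is bounded below on the sections orthogonal to $\ker D_j$. Apply this to conic cut-offs of $\chi_s\rho^{\beta-1}u$. The commutator terms are bounded by $\|\rho^{\beta-2}u\|$, which is finite since $\beta<1$. Letting $s\to\infty$ gives $u\in L^2_{1-\beta}$.

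Thus in this case the signature of $\omega$ is the sum of the indices of the $D_j$, graded by $ic_j$. Theorem \ref{cob} then reduces to Moroianu's theorem for operators satisfying (\ref{dt}).
\end{rem}

\section{A conjecture}

Let $D$ be a twisted Dirac operator on an even-dimensional $\hX$. We conjecture that the regularized eta integral of each $D_j$ converges at large time. We expect that the $L^2$ index is then given by the formula of Atiyah, Patodi and Singer, corrected by a spectral invariant of the limiting cone and by the dimensions of certain spaces of non-$L^2$ solutions. Proposition \ref{ind} controls the resolvent at low energy in operator norm. A proof of the conjecture would need the corresponding estimates for traces, together with an integrable rate of decay for the odd part of the heat trace. We have not established either.

\end{document}
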